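\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ve}{\mathbf{v}}
\newcommand{\Je}{\mathbf{J}}
\newcommand{\He}{\mathbf{H}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde\varepsilon}

\begin{document}

\title{Global Sharp Interface Limit of a Two-Phase Flow with Different Densities and the Gibbs--Thomson Law}
\author{Claude}
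\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that weak solutions of the Navier--Stokes/Cahn--Hilliard system of Abels, Garcke and Gr\"un converge, along a subsequence and for all times, to a weak solution of the Navier--Stokes/Mullins--Sekerka system in which the Gibbs--Thomson law and the Young--Laplace law hold with the mean curvature of the phase boundary itself. The result holds in two and three dimensions for data of bounded energy. Neither convergence of the energies nor smoothness of the limit is assumed. The main step is to show that collapsing transition layers do not change the Gibbs--Thomson law if the chemical potentials are bounded in $W^1_p$ for some $p>d/2$. R\"oger and Tonegawa proved this for $p>d$, which excludes the Cahn--Hilliard equation. Our proof compares the given solution with a single transition layer, obtained by minimizing the energy beneath it.
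\end{abstract}

\section{Introduction and Main Results}

This paper is concerned with the limit of vanishing interfacial thickness $\eps>0$ in the model which Abels, Garcke and Gr\"un \cite{AGG} proposed for two viscous incompressible fluids of different densities:
\begin{align}
\partial_t(\rho\ve)+\di\big(\ve\otimes(\rho\ve+\Je)\big)-\di(2\eta(\varphi)D\ve)+\nabla\pi&=-\eps\di(\nabla\varphi\otimes\nabla\varphi),\label{eq:1}\\
\di\ve&=0,\\
\partial_t\varphi+\ve\cdot\nabla\varphi&=\di(m(\varphi)\nabla\mu),\label{eq:3}\\
\mu&=-\eps\Delta\varphi+\tfrac1\eps W'(\varphi)\label{eq:4}
\end{align}
in $Q=\Omega\times(0,\infty)$, with $\ve=0$ and homogeneous Neumann conditions for $\varphi$ and $\mu$ on $\partial\Omega$. The unknowns are the velocity $\ve$, the pressure $\pi$, the order parameter $\varphi$ and the chemical potential $\mu$. Furthermore, $D\ve$ is the symmetric gradient, $\eta$ the viscosity, $m$ the mobility, $W$ a double-well potential with minima at $\pm1$, and
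\[
\rho=\rho(\varphi)=\tfrac{\tilde\rho_1+\tilde\rho_2}2+\tfrac{\tilde\rho_2-\tilde\rho_1}2\varphi,\qquad
\Je=\tfrac{\tilde\rho_1-\tilde\rho_2}2\,m(\varphi)\nabla\mu .
\]
Formal asymptotics \cite{AGG} predict that $\varphi$ tends to $1$ in a set $E_t$ and to $-1$ outside, that the momentum balance and $\Delta\mu=0$ hold in both phases, and that on the interface
\begin{align}
2(\ve\cdot\nu-\mathcal V)&=[m\nabla\mu]\cdot\nu,\label{eq:stefan}\\
-[2\eta D\ve-\pi\,\mathrm{Id}]\nu&=\sigma\He,\label{eq:YL}\\
2\mu\nu&=\sigma\He .\label{eq:GT}
\end{align}
Here $\sigma=\int_{-1}^1\sqrt{2W}\,ds$, $\nu$ is the inner normal of $E_t$, $[\cdot]$ is the jump in the direction of $\nu$, $\mathcal V$ is the normal velocity and $\He$ is the mean curvature vector. This is the Navier--Stokes/Mullins--Sekerka system, with the Young--Laplace law \eqref{eq:YL} and the Gibbs--Thomson law \eqref{eq:GT}. Diffuse interfaces are used because they pass through coalescence and pinch-off. One therefore wants to know whether these laws are recovered for all times.

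For fixed $\eps$, global weak solutions were constructed by Abels, Depner and Garcke \cite{ADG} and local strong solutions by Abels and Weber \cite{AW}. See \cite{Gi,AGGi,GOW} for later results on strong solutions. Convergence to smooth limit flows was shown by Alikakos, Bates and Chen \cite{ABC} for the Cahn--Hilliard equation and by Abels and Marquardt \cite{AM} for a Stokes/Cahn--Hilliard system. For all times, Chen \cite{Ch} proved convergence of the Cahn--Hilliard equation to a varifold solution. This was extended to two-phase flows by Abels and R\"oger \cite{AR} and by Abels and Lengeler \cite{AL}; compare \cite{LT} for the Navier--Stokes/Allen--Cahn system.

These varifold solutions are not known to satisfy \eqref{eq:YL} and \eqref{eq:GT}. If $\theta$ transition layers collapse onto the same piece of interface, one only obtains $2\mu\nu=\theta\sigma\He$, with an unknown factor $\theta$. The factor disappears if one \emph{assumes} that the energies converge to $\sigma$ times the perimeter, see Luckhaus and Modica \cite{LM}. Global solutions which do satisfy \eqref{eq:GT} have been constructed by approximations with sharp interfaces \cite{Ro,AR,HS,AP}, on the basis of a theorem of Sch\"atzle \cite{S01}. For diffuse interfaces, R\"oger and Tonegawa \cite{RT} obtained \eqref{eq:GT} for chemical potentials bounded in $W^1_p$ with $p>d$, and left the range $d/2<p\le d$ open. Since the dissipation controls $\mu$ only in $H^1$, their theorem does not apply to the Cahn--Hilliard equation in any dimension $d\ge2$. We close this gap.

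\begin{assumption}\label{ass}
\begin{enumerate}
\item $I=(-\ell,\ell)$ with $1<\ell\le\infty$, and $W\in C^3(I)$ is non-negative with $W(\pm1)=0$. There are $s_0\in(-1,1)$, $a\in(0,1)$ and $\kappa>0$ such that $W'>0$ on $(-1,s_0)$, $W'<0$ on $(s_0,1)$, and $W''(s)\ge\kappa$ for $|s|\ge a$.
\item $\Omega\subset\R^d$, $d=2,3$, is a bounded smooth domain.
\item $\eta,m\colon I\to\R$ are continuous and lie between two positive constants, and $\inf_I\rho>0$.
\end{enumerate}
\end{assumption}

This covers the logarithmic Flory--Huggins potential with arbitrary positive densities, once $\varphi$ is scaled so that the wells are at $\pm1$. It also covers the quartic potential with equal densities. We put
\[
e_\eps(u)=\frac\eps2|\nabla u|^2+\frac1\eps W(u),\qquad
\mathcal E_\eps(\ve,\varphi)=\int_\Omega\Big(\frac{\rho(\varphi)}2|\ve|^2+e_\eps(\varphi)\Big)dx .
\]

\begin{definition}\label{def:weak}
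A \emph{weak solution} of \eqref{eq:1}--\eqref{eq:4} with data $(\ve_0,\varphi_0)$ of finite energy is a triple such that, for all $T>0$,
\begin{gather*}
\ve\in L^\infty(0,T;L^2_\sigma(\Omega))\cap L^2(0,T;H^1_0(\Omega)^d),\qquad \mu\in L^2(0,T;H^1(\Omega)),\\
\varphi\in L^\infty(0,T;H^1(\Omega))\cap L^2(0,T;H^2(\Omega)),
\end{gather*}
and the following holds. Almost everywhere, $\varphi\in I$ and \eqref{eq:4} is satisfied together with its Neumann condition. For all solenoidal $\bpsi\in C_c^\infty(\Omega\times[0,\infty))^d$ and all $\zeta\in C_c^\infty(\overline\Omega\times[0,\infty))$,
\begin{gather}
\begin{split}
\int_Q\Big(\rho\ve\cdot\partial_t\bpsi+\ve\cdot\big((\rho\ve+\Je)\cdot\nabla\big)\bpsi-2\eta(\varphi)D\ve:D\bpsi\Big)\qquad\\
+\int_\Omega\rho(\varphi_0)\ve_0\cdot\bpsi(0)=\int_Q\varphi\nabla\mu\cdot\bpsi,
\end{split}\label{eq:w1}\\
\int_Q\big(\varphi\,\partial_t\zeta+\varphi\ve\cdot\nabla\zeta-m(\varphi)\nabla\mu\cdot\nabla\zeta\big)+\int_\Omega\varphi_0\zeta(0)=0.\label{eq:w2}
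\end{gather}
Finally, for almost all $t$,
\begin{equation}\label{eq:energy}
\mathcal E_\eps(\ve(t),\varphi(t))+\int_0^t\!\!\int_\Omega\big(2\eta(\varphi)|D\ve|^2+m(\varphi)|\nabla\mu|^2\big)\le\mathcal E_\eps(\ve_0,\varphi_0).
\end{equation}
\end{definition}

The solutions of \cite{ADG} have these properties. For a set $E$ of finite perimeter let $\partial^*E$ be the reduced boundary in the open set under consideration and $\nu$ the inner normal. We call $\partial^*E$ \emph{$C^2$-rectifiable} if countably many $C^2$-hypersurfaces $M_i$ cover it up to an $\Ha^{d-1}$-null set. In this case we set $\He_E=\He_{M_i}$ on $\partial^*E\cap M_i$. Two $C^2$-hypersurfaces have the same mean curvature vector at almost every common point, so $\He_E$ is determined almost everywhere by $E$ alone. The notation for varifolds is recalled in Section~\ref{sec:prelim}.

\begin{theorem}[Global sharp interface limit]\label{thm:main}
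Let Assumption~\ref{ass} hold, and let $(\ve_j,\varphi_j,\mu_j)$ be weak solutions for $\eps=\eps_j\to0$ with data $(\ve_{0,j},\varphi_{0,j})$. Suppose that the initial energies converge to some $\mathcal E_0<\infty$ and that the mean values of $\varphi_{0,j}$ converge to a number in $(-1,1)$. Then, for a subsequence and all $T>0$,
\begin{gather*}
\varphi_j\to\varphi\ \text{ in }C([0,T];L^2(\Omega)),\qquad \ve_j\to\ve\ \text{ in }L^2(\Omega\times(0,T))^d,\\
(\ve_j,\mu_j)\rightharpoonup(\ve,\mu)\ \text{ in }L^2(0,T;H^1(\Omega))^{d+1},\qquad \ve_{0,j}\rightharpoonup\ve_0\ \text{ in }L^2(\Omega)^d,
\end{gather*}
where $\varphi(t)=2\chi_{E_t}-1$ with sets $E_t$ of uniformly bounded perimeter. The limit has the following properties.
\begin{enumerate}
\item It satisfies \eqref{eq:w1} and \eqref{eq:w2} with $\varphi_0=\varphi(0)$.
\item For almost every $t>0$, $\partial^*E_t$ is $C^2$-rectifiable and
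\[
\sigma\He_{E_t}=2\mu(t)\nu\qquad\Ha^{d-1}\text{-a.e. on }\partial^*E_t .
\]
The right-hand side of \eqref{eq:w1} equals $-\sigma\int_0^\infty\int_{\partial^*E_t}\He_{E_t}\cdot\bpsi\,d\Ha^{d-1}dt$.
\item For almost every $t>0$ there is an integral varifold $V_t$ in $\Omega$ with $\|V_t\|\ge|\nabla\chi_{E_t}|$ and $\He_{V_t}\in L^4_{\rm loc}(\|V_t\|)$ such that $\sigma\|V_t\|$ is a limit point of the measures $e_{\eps_j}(\varphi_j(t))\,dx$. Almost everywhere, $\He_{V_t}=\He_{E_t}$ on $\partial^*E_t$, and $\He_{V_t}=0$ outside $\partial^*E_t$ and wherever the multiplicity exceeds one. Moreover,
\[
\int_\Omega\frac{\rho(\varphi(t))}2|\ve(t)|^2+\sigma\|V_t\|(\Omega)+\int_0^t\!\!\int_\Omega\big(2\eta(\varphi)|D\ve|^2+m(\varphi)|\nabla\mu|^2\big)\le\mathcal E_0 .
\]
\end{enumerate}
\end{theorem}

Equation \eqref{eq:w2} for the limit is the weak form of $\Delta\mu=0$ and \eqref{eq:stefan}. Thus all three interface conditions are recovered. The theorem rests on an elliptic result, which holds in every dimension. Let $U\subset\R^d$ be open, $d\ge2$ and $p>d/2$. We call a sequence $(\eps_j,u_j,f_j)$ \emph{admissible in $U$} if $\eps_j\to0$, the functions $u_j\in H^1_{\rm loc}(U)$ take values in $I$, $W'(u_j)\in L^1_{\rm loc}(U)$, and
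\begin{equation}\label{eq:adm}
-\eps_j\Delta u_j+\frac1{\eps_j}W'(u_j)=f_j,\qquad
\sup_j\Big(\int_Ue_{\eps_j}(u_j)\,dx+\|f_j\|_{W^1_p(U)}\Big)<\infty .
\end{equation}
By a theorem of Tonegawa \cite{To}, stated as Theorem~\ref{thm:T} below, a subsequence satisfies
\begin{equation}\label{eq:conv}
u_j\to2\chi_E-1\ \text{a.e.},\qquad f_j\rightharpoonup f\ \text{in }W^1_p(U),\qquad e_{\eps_j}(u_j)\,dx\overset{*}{\rightharpoonup}\sigma\|V\|,
\end{equation}
where $V$ is an integral varifold. We denote its multiplicity by $\theta$.

\begin{theorem}[Gibbs--Thomson law]\label{thm:GT}
Let $W$ be as in Assumption~\ref{ass}, $d\ge2$ and $p>d/2$. If an admissible sequence satisfies \eqref{eq:conv}, then $\partial^*E$ is $C^2$-rectifiable and
\[
\sigma\He_E=\sigma\He_V=2f\nu,\qquad(\theta-1)f=0\qquad\Ha^{d-1}\text{-a.e. on }\partial^*E .
\]
At $\|V\|$-almost every point outside $\partial^*E$ we have $\He_V=0$, with $f\le0$ if $E$ has density one at that point and $f\ge0$ if $E$ has density zero.
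\end{theorem}

\begin{corollary}\label{cor}
Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item Theorem~\ref{thm:main} remains true for the Cahn--Hilliard equation, that is, with $\ve_j=0$ and \eqref{eq:w1} omitted. The limit is a global weak solution of the Mullins--Sekerka flow which satisfies \eqref{eq:GT}.
\item Let $\eps_j\to0$ and let $u_j\in H^2(\Omega)$ have bounded energy and converge in $L^1$ to $2\chi_E-1$, where $0<|E|<|\Omega|$. Let $f_j=-\eps_j\Delta u_j+W'(u_j)/\eps_j\in H^1(\Omega)$. If $L=\liminf_j\int_\Omega|\nabla f_j|^2$ is finite, then $\partial^*E$ is $C^2$-rectifiable and
\[
L\ge\inf\Big\{\int_\Omega|\nabla g|^2:\ g\in H^1(\Omega),\ 2g\nu=\sigma\He_E\text{ a.e. on }\partial^*E\Big\}.
\]
\end{enumerate}
\end{corollary}

The second statement is, for $d=2,3$, the $H^1$-version of De Giorgi's conjecture formulated by Le \cite{Le}, who proved it for constant multiplicity.

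\begin{remark}
We do not claim that the energies converge. Hidden interfaces occur for admissible sequences, and they can destroy the formulation of \eqref{eq:GT} through the first variation of the perimeter, see Sch\"atzle \cite{S97}. For this reason \eqref{eq:GT} is stated pointwise, as in \cite{Ro,AR,RT}. Our statements concern the interior of $\Omega$ and do not include the contact angle.
\end{remark}

We prove Theorem~\ref{thm:GT} by comparison, as R\"oger and Tonegawa do. Their barriers are built from the one-dimensional profile and need pointwise control of $f_j$, which fails for $p\le d$. We use a small modification of $u_j$ as an obstacle and minimize the energy beneath it, keeping the rough potential $f_j$. Since the obstacle is a supersolution, the minimizer solves the unconstrained equation. Since it is a minimizer, it has only one transition layer, however many layers $u_j$ has. Its limit is therefore a graph with the correct mean curvature. The maximum principle is applied only after the passage to the limit, where an integral bound on $f$ is enough.

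Section~\ref{sec:prelim} collects notation and known results. In Section~\ref{sec:main} the main results are derived from two propositions. The first, a one-sided bound on the curvature, is the core of the paper and is proved in Section~\ref{sec:barrier}. The second, on second order contact, is proved in Section~\ref{sec:contact}.

\section{Preliminaries}\label{sec:prelim}

We write $n=d-1$ and $x=(x',x_d)$. Balls in $\R^d$ and $\R^n$ are denoted by $B_r$ and $B'_r$. An integral $n$-varifold $V$ has the weight $\|V\|=\theta\Ha^n$, carried by a rectifiable set with tangent planes $S$. Its first variation is $\delta V(X)=\int\di_SX\,d\|V\|$, and it has mean curvature $\He_V$ if $\delta V(X)=-\int\He_V\cdot X\,d\|V\|$ for all $X\in C_c^1$, see \cite{Si}.

Theorem~\ref{thm:GT} is local, so we may and do assume $d/2<p<d$. Then
\[
p^*=\frac{pd}{d-p}>d,\qquad q=\frac{pn}{d-p}>n .
\]
Sobolev functions are identified with their precise representatives. We call $x_0$ a \emph{regular point} of $f\in W^1_p(U)$ if $f(x_0+r\,\cdot)-f(x_0)\to0$ in $W^1_{p,\rm loc}(\R^d)$ as $r\to0$. This holds at every Lebesgue point with $r^{p-d}\int_{B_r(x_0)}|\nabla f|^p\to0$, and hence $\Ha^n$-almost everywhere \cite[Chapter 3]{Zi}.

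Let $\Phi(s)=\int_{-1}^s\sqrt{2W}$ for $|s|\le1$, continued by the constants $0$ and $\sigma$. Then
\begin{equation}\label{eq:MM}
|\nabla\Phi(u)|\le e_\eps(u),\qquad(|s|-1)^2\le CW(s).
\end{equation}
Consequently \cite{Mo}, on a bounded Lipschitz domain a sequence of bounded energy with $\eps_j\to0$ is precompact in $L^2$, and its limit points have the form $2\chi_E-1$ with $E$ of finite perimeter. In \eqref{eq:conv} we have $|\nabla\chi_E|\le\|V\|$.

\begin{lemma}\label{lem:sup}
For an admissible sequence and compact $K\subset U$ the following holds.
\begin{enumerate}
\item $\sup_K(|u_j|-1)_+\to0$.
\item $\int_{K\cap\{u_j<-1\}}e_{\eps_j}(u_j)\to0$.
\item If $u_j\to1$ uniformly in a neighbourhood of $K$, then $\int_Ke_{\eps_j}(u_j)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index and let $\xi$ be a cut-off function which equals one near $K$. By Kato's inequality, $z=(|u|-1)_+$ satisfies $-\eps^2\Delta z+\kappa z\le\eps|f|$. Hence
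\[
(-\eps^2\Delta+\kappa)(\xi z)\le\eps\xi|f|-\eps^2\big(2\di(z\nabla\xi)-z\Delta\xi\big).
\]
The fundamental solution of this operator is positive, decays exponentially on the scale $\eps$, and has norm $C\eps^{-d/p^*}$ in the dual of $L^{p^*}$. Thus $z\le C\eps^{1-d/p^*}+Ce^{-c/\eps}$ on $K$, which is the first claim.

For the other two let $z=\min(u+1,0)$ and $z=u-1$, respectively. In both cases $z\to0$ uniformly on $\spt\xi$ for a suitable $\xi$. Testing \eqref{eq:adm} with $\xi^2z$ gives
\[
\int\xi^2\Big(\eps|\nabla z|^2+\frac1\eps W'(u)z\Big)=\int\xi^2fz-2\eps\int\xi z\nabla\xi\cdot\nabla z\to0 .
\]
By convexity, $W(u)\le W'(u)z$ on $\{z\ne0\}\cap\spt\xi$.
\end{proof}

By the first statement, only the values of $W$ near $[-1,1]$ matter in local questions. In such questions we therefore assume that $\ell=\infty$ and that $W''$ is bounded. Then $u_j$ is locally uniformly bounded and belongs to $W^3_{p,\rm loc}$ by elliptic regularity, as required in \cite{To}. The following is the main theorem of that paper in our normalization. It extends work of Hutchinson and Tonegawa \cite{HT}.

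\begin{theorem}[Tonegawa]\label{thm:T}
Every admissible sequence has a subsequence for which \eqref{eq:conv} holds with an integral $n$-varifold $V$, and $u_j\to\pm1$ locally uniformly in $U\setminus\spt\|V\|$. Moreover,
\begin{equation}\label{eq:fv}
\sigma\,\delta V(X)=2\int_E\di(fX)\,dx\qquad\text{for all }X\in C_c^1(U)^d .
\end{equation}
\end{theorem}

Accordingly, $U\setminus\spt\|V\|$ is the disjoint union of two open sets $U_\pm$ on which $u_j\to\pm1$. The next lemma is a variant of the monotonicity formula in \cite{S01}. We fix a smooth non-increasing $\gamma\colon[0,\infty)\to[0,1]$ with $\gamma=1$ on $[0,\frac12]$ and $\gamma=0$ on $[1,\infty)$. For a given point $y$ we put $\gamma_s(x)=\gamma(|x-y|/s)$. Since $\gamma'\le0$,
\begin{equation}\label{eq:gamma}
\di_S\big(\gamma_s\,(x-y)\big)\ge-s^{n+1}\partial_s(s^{-n}\gamma_s).
\end{equation}

\begin{lemma}\label{lem:trace}
Let $V$ be an integral varifold in $U$ with $|\nabla\chi_E|\le\|V\|$ which satisfies \eqref{eq:fv}. Suppose that $f=g+k$ with $k\in C^1(U)$ and $\|V\|(U)+\|g\|_{W^1_p(U)}+\|k\|_{L^\infty(U)}\le N$. Then
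\begin{equation}\label{eq:thetaH}
\sigma\theta\He_V=2f\nu\ \text{ on }\partial^*E,\qquad\He_V=0\ \text{ elsewhere},
\end{equation}
$\|V\|$-almost everywhere. For compact $K\subset U$, $y\in K$, $s\le c$ and $h\in W^1_p(U)$,
\[
\|V\|(B_s(y))\le Cs^n,\quad\|h\|_{L^q(K;\|V\|)}\le C\|h\|_{W^1_p(U)},\quad\|\He_V\|_{L^q(K;\|V\|)}\le C,
\]
where $c,C>0$ depend only on $K,U,N,p,\sigma$.
\end{lemma}

\begin{proof}
Let $\Theta(s)=s^{-n}\int\gamma_s\,d\|V\|$. We insert $X=\gamma_s\,(x-y)$ in \eqref{eq:fv} and integrate the term with $k$ by parts. By \eqref{eq:gamma} and the Sobolev embedding,
\[
\Theta'(s)\ge-C\Theta(s)-Cs^{-d}\int_{B_s(y)}(|g|+s|\nabla g|)\ge-C\Theta(s)-Cs^{1-d/p}.
\]
Since $p>d/2$, the last term is integrable, and the first estimate follows. The second is Adams' trace inequality for measures with this growth \cite[Theorem 4.7.2]{Zi}. By approximation it implies
\begin{equation}\label{eq:gauss}
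\int_E\di(hX)\,dx=-\int_{\partial^*E}h\,X\cdot\nu\,d\Ha^n\qquad\text{for }h\in W^1_p(U),\ X\in C^1_c(U)^d .
\end{equation}
This gives \eqref{eq:thetaH} and the third estimate.
\end{proof}

\begin{theorem}[Menne {\cite[Theorem 1]{Me}}]\label{thm:menne}
Let $V$ be an integral $n$-varifold of locally bounded first variation. Then countably many $n$-dimensional $C^2$-submanifolds $M_i$ cover $\|V\|$-almost all of $U$, and $\He_V=\He_{M_i}$ holds $\|V\|$-almost everywhere on $M_i$.
\end{theorem}

We use Allard's regularity theorem in the following form. Let
\[
Z=B'_5\times(-1,1),\qquad Z'=B_4'\times(-\tfrac12,\tfrac12).
\]

\begin{lemma}\label{lem:allard}
Let $V_i$ be integral varifolds in $Z$ such that $\He_{V_i}$ is bounded in $L^q_{\rm loc}(\|V_i\|)$ and $\|V_i\|$ converges weakly-$*$ to $\Ha^n$ restricted to $\{y_d=0\}$. Then, for large $i$, $V_i$ coincides in $Z'$ with the multiplicity one graph of a function $h_i$, and $h_i\to0$ in $C^1(\overline{B_4'})$.
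\end{lemma}

\begin{proof}
By the monotonicity formula the supports converge locally to $\{y_d=0\}$ in the Hausdorff distance. On balls of a small fixed radius centred on the supports, the mass ratios tend to one and the scaled $L^q$-norms of $\He_{V_i}$ are small. Allard's theorem (\cite[Section 8]{Al}, \cite[Theorem 24.2]{Si}) yields local graphs with uniform $C^{1,1-n/q}$-bounds, and the claim follows.

For $n=1$ and $q<2$, a case not needed for Theorem~\ref{thm:main}, we add a direct argument. Let $\tau$ be the unit tangent with $\tau_1\ge0$, and let $\xi=\xi(y_1)\ge0$ be a test function. We work in $\{|y_2|<\frac12\}$. The field $\xi y_2e_2$ shows that $\tau_2\to0$ in $L^2_{\rm loc}$. The fields $\xi\phi(y_2)e_2$ and the area formula give, for almost all $t$,
\[
\sum_{y_2=t}\xi\theta|\tau_2|\le\int\big(\xi|\He_{V_i}|+|\xi'||\tau_2|\big)\,d\|V_i\| .
\]
Choosing $\xi$ with short support, we obtain $\tau_2\to0$ in $L^\infty_{\rm loc}$. The fields $\xi e_1$ show that the oscillation of $t\mapsto\sum_{y_1=t}\theta\tau_1$ on an interval $J$ is at most $\int_{\{y_1\in J\}}|\He_{V_i}|\,d\|V_i\|$. This function tends to one in distributions, hence locally uniformly. So almost every vertical line carries exactly one point $(t,h_i(t))$, of multiplicity one. Finally, the fields $\xi e_1$, $\xi e_2$ and $\xi y_2e_1$ show that $\tau_1$, $\tau_2$ and $h_i\tau_1$ are absolutely continuous in $t$. Thus $h_i\in C^1$ and $h_i'=\tau_2/\tau_1\to0$.
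\end{proof}

The last lemma goes back to Chen \cite{Ch}.

\begin{lemma}\label{lem:mean}
For $N>0$ and $b\in(0,1)$ there are $C,\eps_0>0$ with the following property. Let $\eps\le\eps_0$, let $u\in H^2(\Omega)$ have mean value in $[-b,b]$ and $\int_\Omega e_\eps(u)\le N$, and let $f=-\eps\Delta u+W'(u)/\eps\in H^1(\Omega)$. Then $\|f\|_{H^1}\le C(1+\|\nabla f\|_{L^2})$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\eps_j\to0$ for which the mean values $c_j$ of $f_j$ satisfy $(1+\|\nabla f_j\|_{L^2})/|c_j|\to0$. Thus $f_j/c_j\to1$ in $H^1$, and we may assume $u_j\to u$ in $L^2$ with $|u|=1$. For $X\in C_c^\infty(\Omega)^d$, multiplication of the equation by $X\cdot\nabla u_j$ gives
\[
\int_\Omega\big(e_{\eps_j}(u_j)\di X-\eps_j\nabla u_j\otimes\nabla u_j:\nabla X\big)=\int_\Omega u_j\di(f_jX).
\]
The left-hand side is bounded. Dividing by $c_j$ we get $\int_\Omega u\di X=0$. Hence $u\equiv1$ or $u\equiv-1$, which contradicts the condition on the mean value.
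\end{proof}

\section{Proof of the Main Results}\label{sec:main}

In the next two propositions $V$, $E$, $f$ and $U_\pm$ belong to an admissible sequence for which the conclusions of Theorem~\ref{thm:T} hold.

\begin{proposition}\label{prop:barrier}
Let $x_0\in\spt\|V\|$ be a regular point of $f$ and let $\varsigma\in\{+,-\}$. Suppose that, in orthonormal coordinates centred at $x_0$,
\[
\{x\in B_{r_0}:x_d<P(x')\}\subset U_\varsigma
\]
for some $r_0>0$ and some quadratic form $P$ on $\R^n$. Then $\sigma\Delta P+2\varsigma f(x_0)\le0$.
\end{proposition}

The multiplicity does not appear in this inequality. The proof is given in Section~\ref{sec:barrier}.

\begin{proposition}\label{prop:contact}
Let $M\subset U$ be a $C^2$-hypersurface. For $\|V\|$-almost every $x_0\in M$,
\[
\sup\{\operatorname{dist}(x,M):x\in\spt\|V\|\cap B_r(x_0)\}=o(r^2)\qquad\text{as }r\to0 .
\]
\end{proposition}

The proof is given in Section~\ref{sec:contact}.

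\begin{proof}[Proof of Theorem~\ref{thm:GT}]
We pass to a subsequence as in Theorem~\ref{thm:T}. By Lemma~\ref{lem:trace}, Theorem~\ref{thm:menne} applies to $V$. Since $|\nabla\chi_E|\le\|V\|$, the set $\partial^*E$ is $C^2$-rectifiable and $\He_E=\He_V$ almost everywhere on it.

Almost every $x_0$ with respect to $\|V\|$ has the following properties. It is a regular point of $f$ in $\spt\|V\|$. It lies on one of the $M_i$, with $\He_V(x_0)=\He_{M_i}(x_0)$, and Proposition~\ref{prop:contact} applies there. Finally, by Federer's theorem, either $x_0\in\partial^*E$ or $E$ has density zero or one at $x_0$.

Fix such a point. Choose coordinates centred at $x_0$ in which $M_i$ is given by $x_d=P_0(x')+o(|x'|^2)$ with a quadratic form $P_0$. Then $\He_V(x_0)=(\Delta P_0)e_d$. For every $\tau>0$ and sufficiently small $r_0$, the connected sets
\[
\{x\in B_{r_0}:x_d<P_0(x')-\tau|x'|^2\},\qquad\{x\in B_{r_0}:x_d>P_0(x')+\tau|x'|^2\}
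\]
do not meet $\spt\|V\|$. They therefore lie in $U_{\varsigma_1}$ and $U_{\varsigma_2}$, respectively, with signs independent of $\tau$. We apply Proposition~\ref{prop:barrier} to both, reflecting $x_d$ for the second one, and let $\tau\to0$:
\begin{equation}\label{eq:two}
\sigma\Delta P_0+2\varsigma_1f(x_0)\le0,\qquad-\sigma\Delta P_0+2\varsigma_2f(x_0)\le0 .
\end{equation}
If $x_0\in\partial^*E$, then $\varsigma_1=-\varsigma_2$ and $\nu(x_0)=\varsigma_2e_d$. In this case \eqref{eq:two} says that $\sigma\He_V(x_0)=2f(x_0)\nu(x_0)$. Comparison with \eqref{eq:thetaH} yields $(\theta-1)f=0$ almost everywhere on $\partial^*E$. If $E$ has density one or zero at $x_0$, then both signs are $+$ or both are $-$, respectively, and the sum of the two inequalities gives the asserted sign of $f(x_0)$. That $\He_V=0$ outside $\partial^*E$ is part of \eqref{eq:thetaH}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
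By a diagonal argument it suffices to work on a fixed interval $(0,T)$. Subsequences are not relabelled. The first step is standard, compare \cite{Ch,AL}.

\emph{Step 1: Compactness.} By \eqref{eq:energy} and Korn's inequality, $\ve_j$ is bounded in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ and $\nabla\mu_j$ is bounded in $L^2(0,T;L^2)$. The mean value of $\varphi_j$ is conserved by \eqref{eq:w2}. Hence Lemma~\ref{lem:mean} bounds $\mu_j$ in $L^2(0,T;H^1)$, and the weak convergences follow.

By \eqref{eq:w2}, $\partial_t\varphi_j$ is bounded in $L^2(0,T;H^3(\Omega)')$. In particular $\varphi_j\in C([0,T];L^2)$, and a subsequence converges in $C([0,T];H^3(\Omega)')$. By \eqref{eq:MM}, $\Phi(\varphi_j(t))$ is bounded in $BV(\Omega)$ and $|\varphi_j(t)|\to1$ in $L^2$, uniformly in $t$. So every sequence $\varphi_j(t_j)$ is precompact in $L^2$. It follows that $\varphi_j\to\varphi=2\chi_{E_t}-1$ in $C([0,T];L^2)$.

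The coefficients $\rho_j=\rho(\varphi_j)$, $\eta(\varphi_j)$ and $m(\varphi_j)$ lie between positive constants, and we may assume that they converge almost everywhere. For solenoidal $\bpsi\in C_c^\infty(\Omega)^d$, \eqref{eq:w1} shows that $t\mapsto\int_\Omega\rho_j\ve_j\cdot\bpsi$ is bounded in $H^1(0,T)$. Since $\rho_j\ve_j$ is bounded in $L^\infty(0,T;L^2)$, it converges to $\rho\ve$ strongly in $L^2(0,T;(H^1_0\cap L^2_\sigma)')$. Therefore
\[
\int_0^T\!\!\int_\Omega\rho_j|\ve_j|^2\to\int_0^T\!\!\int_\Omega\rho|\ve|^2,
\]
and $\ve_j\to\ve$ in $L^2(\Omega\times(0,T))$. Now each term of \eqref{eq:w1} and \eqref{eq:w2} contains at most one factor which converges only weakly. This proves the first assertion.

\emph{Step 2: Fixed times.} By Fatou's lemma, for almost every $t$ equation \eqref{eq:4} and inequality \eqref{eq:energy} hold for all $j$, $\ve_j(t)\to\ve(t)$ in $L^2$, and $\liminf_j\|\mu_j(t)\|_{H^1}<\infty$. We call such $t$ good.

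Let $t$ be good and let $f$ be the weak limit in $H^1$ of any subsequence of $\mu_j(t)$. There is at least one such $f$. The corresponding subsequence of $(\eps_j,\varphi_j(t),\mu_j(t))$ is admissible with $p=2$ if $d=3$ and with $p=8/5$ if $d=2$. In both cases $q=4$. Theorems~\ref{thm:T} and~\ref{thm:GT} and Lemma~\ref{lem:trace} provide a varifold $V_t$ as in the third assertion. The energy inequality follows from \eqref{eq:energy} by lower semicontinuity. Moreover, $\partial^*E_t$ is $C^2$-rectifiable, and by \eqref{eq:gauss}
\begin{equation}\label{eq:cluster}
L_{t,X}(f):=2\int_{E_t}\di(fX)\,dx=-\sigma\int_{\partial^*E_t}\He_{E_t}\cdot X\,d\Ha^n=:c_{t,X}
\end{equation}
for all $X\in C_c^1(\Omega)^d$. The number $c_{t,X}$ does not depend on the subsequence.

\emph{Step 3: Identification of the chemical potential.} The functions $f$ of Step 2 need not coincide with $\mu(t)$. We show that $\mu(t)$ satisfies \eqref{eq:cluster} nevertheless, by a truncation argument of the kind used by R\"oger \cite{Ro}. For $k\in\mathbb N$ let $a_j^k$ be the characteristic function of $\{t:\|\mu_j(t)\|_{H^1}\le k\}$. We may assume that
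\[
(a_j^k,a_j^k\mu_j)\rightharpoonup(a^k,\mu^k)\qquad\text{in }L^2(0,T;\R\times H^1(\Omega))
\]
for every $k$. Chebyshev's inequality and lower semicontinuity give
\[
\|1-a^k\|_{L^1(0,T)}+\|\mu-\mu^k\|_{L^1(0,T;H^1)}\le C/k .
\]
Since \eqref{eq:cluster} holds for every weak limit point, for good $t$ and all $X$ and $k$ we have
\[
L_{t,X}\big(a_j^k(t)\mu_j(t)\big)-c_{t,X}\,a_j^k(t)\to0\qquad\text{as }j\to\infty .
\]
By Mazur's lemma, suitable convex combinations of the tails of $(a_j^k,a_j^k\mu_j)_j$ converge to $(a^k,\mu^k)$ for almost every $t$. Hence $L_{t,X}(\mu^k(t))=c_{t,X}a^k(t)$ for $t$ outside a null set independent of $X$. Letting $k\to\infty$ along a subsequence, we obtain $L_{t,X}(\mu(t))=c_{t,X}$ for almost all $t$ and all $X$.

By \eqref{eq:gauss} this is the Gibbs--Thomson law. For solenoidal $X$ we have $L_{t,X}(\mu(t))=\int_\Omega\varphi(t)\nabla\mu(t)\cdot X$, which gives the formula for the right-hand side of \eqref{eq:w1}.
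\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Equation \eqref{eq:w1} was used above only for the statements on $\ve$, so the first part is already proved. For the second part take a subsequence along which $L$ is attained. By Lemma~\ref{lem:mean} we may assume $f_j\rightharpoonup f$ in $H^1(\Omega)$. By Theorem~\ref{thm:GT}, $f$ is one of the competitors in the infimum, and $\int_\Omega|\nabla f|^2\le L$.
\end{proof}

\section{Comparison with a Single Transition Layer}\label{sec:barrier}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
Replacing $(u_j,f_j,W(s))$ by $(-u_j,-f_j,W(-s))$ if necessary, we assume $\varsigma=+$. Let $x_0=0$, and suppose that $\sigma\Delta P+2f(0)>0$. We choose $\lambda>0$ so small that
\begin{equation}\label{eq:psi}
\psi(y')=P(y')+\lambda(1-|y'|^2)\qquad\text{satisfies}\qquad\sigma\Delta\psi+2f(0)>0 .
\end{equation}
Note that $\psi(0)=\lambda$ and that $\psi\le P-3\lambda$ outside $B_2'$. We shall show that $u_j\to1$ uniformly near the origin along a subsequence. In Steps 1--3 the radius $r>0$ is small and fixed, and $j\to\infty$. In Steps 4 and 5 we let $r\to0$.

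\emph{Step 1: A supersolution.} Put $\te_j=\eps_j/r$ and $\tilde u_j(y)=u_j(ry)$. Then
\[
-\te_j\Delta\tilde u_j+\frac1{\te_j}W'(\tilde u_j)=rf_j(ry)
\]
near $\overline Z$. The compact set $G=\{y\in\overline Z:y_d\le r(P(y')-\lambda)\}$ satisfies $rG\subset U_+$. Therefore
\begin{equation}\label{eq:G}
\tilde u_j\to1\ \text{ uniformly on }G,\qquad\int_Ge_{\te_j}(\tilde u_j)\to0 .
\end{equation}

We introduce a force which holds an interface near the graph of $r\psi$ away from the origin. Let $\beta\colon\R^n\to[0,1]$ be smooth with $\beta=0$ in $B_2'$ and $\beta=1$ outside $B_3'$. Let $\omega\colon\R\to[-1,1]$ be smooth with $\omega=1$ on $(-\infty,0]$ and $\omega=-1$ on $[1,\infty)$. Define
\[
k_r(y)=\beta(y')\,\omega\Big(\frac{y_d-r\psi(y')}{\lambda r}\Big).
\]
If $k_r(y)>0$, then $|y'|\ge2$ and $y_d<r(\psi+\lambda)\le r(P-2\lambda)$. Hence there is $\zeta\in C^\infty(\overline Z)$, supported in $G$, with $\zeta\ge0$ and $\kappa\zeta\ge k_r$. We set
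\[
\bar u_j=\tilde u_j+\te_j\zeta,\qquad F_j=rf_j(r\,\cdot)+k_r-\te_j^{\,2}\Delta\zeta .
\]
For large $j$ we have $\tilde u_j\ge a$ on $G$, so that $W'(\bar u_j)-W'(\tilde u_j)\ge\kappa\te_j\zeta$ in $Z$. Thus
\begin{equation}\label{eq:super}
-\te_j\Delta\bar u_j+\frac1{\te_j}W'(\bar u_j)\ge F_j\qquad\text{in }Z .
\end{equation}
The functions $F_j$ converge, weakly in $W^1_p(Z)$ and strongly in $L^2(Z)$, to
\[
F^r=rf(0)+rg_r+k_r,\qquad g_r=f(r\,\cdot)-f(0).
\]
Since $0$ is a regular point, $g_r\to0$ in $W^1_p(Z)$ as $r\to0$.

\emph{Step 2: A solution beneath it.} For $w\in H^1(Z)$ let
\[
\mathcal R_j(w)=\int_Z\big(e_{\te_j}(w)+\partial_d\Phi(w)\big)dy,\qquad\mathcal J_j(w)=\mathcal R_j(w)-\int_ZF_jw\,dy .
\]
By \eqref{eq:MM}, the integrand of $\mathcal R_j$ lies between $0$ and $2e_{\te_j}(w)$. The integral of $\partial_d\Phi(w)$ depends only on the trace of $w$ and takes the place of boundary conditions. It is weakly continuous on $H^1(Z)$, and
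\begin{equation}\label{eq:null}
\Big|\int_Z\partial_d\Phi(w)\,dy\Big|\le\sigma|B_5'| .
\end{equation}
By the direct method, $\mathcal J_j$ has a minimizer $w_j$ in $\{w\in H^1(Z):w\le\bar u_j\}$. We claim that
\begin{equation}\label{eq:EL}
-\te_j\Delta w_j+\frac1{\te_j}W'(w_j)=F_j\qquad\text{in }Z .
\end{equation}
This is the principle behind the variational method of sub- and supersolutions, see \cite[Section I.2]{St}. Let $\xi\in C_c^\infty(Z)$, $t\in\R$ and $z=(w_j+t\xi-\bar u_j)_+$, so that $0\le z\le|t\xi|$. The minimum and the maximum of $w_j+t\xi$ and $\bar u_j$ are $w_j+t\xi-z$ and $\bar u_j+z$. Hence
\[
\mathcal J_j(w_j+t\xi)=\mathcal J_j(w_j+t\xi-z)+\mathcal J_j(\bar u_j+z)-\mathcal J_j(\bar u_j).
\]
The first term on the right is at least $\mathcal J_j(w_j)$. Since $z\ge0$ has compact support, \eqref{eq:super} and Taylor's formula give
\[
\mathcal J_j(\bar u_j+z)-\mathcal J_j(\bar u_j)\ge-\frac{\|W''\|_\infty}{2\te_j}\int_Zz^2\ge-C(j,\xi)\,t^2 .
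\]
So the derivative of $\mathcal J_j(w_j+t\xi)$ vanishes at $t=0$, which is \eqref{eq:EL}.

\emph{Step 3: The energy of $w_j$.} Let $s=r(\lambda+\sup_{B_5'}|P|)$, so that $\overline Z\cap\{y_d\le-s\}\subset G$. By cutting off the one-dimensional optimal profile we find Lipschitz functions $\phi_j\colon\R\to[-1,1]$ such that $\phi_j=1$ on $(-\infty,-3s]$, $\phi_j=-1$ on $[-s,\infty)$, $\phi_j\to-\sgn(\cdot+2s)$ almost everywhere, and $\int_\R e_{\te_j}(\phi_j)\to\sigma$. Viewed as functions of $y_d$ on $Z$, they satisfy $\mathcal R_j(\phi_j)\to0$.

The function $w_j^0=\min(\tilde u_j,\phi_j)$ is a competitor. It differs from $\phi_j$ only in $G\cup\{\tilde u_j<-1\}$. By \eqref{eq:G} and Lemma~\ref{lem:sup}, $\mathcal R_j(w_j^0)\to0$. Moreover, $w_j^0\to2\chi_{D_r}-1$ in $L^2(Z)$, where $D_r=Z\cap\{y_d<-2s\}$. Minimality yields
\begin{equation}\label{eq:comp}
\mathcal R_j(w_j)\le\int_ZF_j(w_j-w_j^0)\,dy+o(1).
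\end{equation}
We have $\|w_j\|_{L^2}^2\le C+C\te_j\int_Ze_{\te_j}(w_j)$ by \eqref{eq:MM}. Together with \eqref{eq:null} and \eqref{eq:comp} this shows that $\limsup_j\int_Ze_{\te_j}(w_j)\le C$, with $C$ independent of $r$.

Thus $(\te_j,w_j,F_j)$ is admissible in $Z$. We pass to a subsequence as in Theorem~\ref{thm:T}, which may depend on $r$, and denote the limit set and the limit varifold by $A_r$ and $V^r$. Then $\|V^r\|(Z)\le C$ and $w_j\to2\chi_{A_r}-1$ in $L^2(Z)$. The integrand of $\mathcal R_j(w_j)$ converges weakly-$*$ to the non-negative measure $\sigma(\|V^r\|+\partial_d\chi_{A_r})$. Hence
\begin{equation}\label{eq:excess}
\sigma\big(\|V^r\|+\partial_d\chi_{A_r}\big)(Z)\le2\int_ZF^r(\chi_{A_r}-\chi_{D_r})\,dy .
\end{equation}

\emph{Step 4: The limit is a graph.} Let $D=Z\cap\{y_d<0\}$. As $r\to0$ we have $F^r\to-\beta\sgn y_d$ and $\chi_{D_r}\to\chi_D$ in $L^2(Z)$. So \eqref{eq:excess} becomes
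\begin{equation}\label{eq:excess2}
\sigma\big(\|V^r\|+\partial_d\chi_{A_r}\big)(Z)+2\int_Z\beta\,|\chi_{A_r}-\chi_D|\,dy\to0 .
\end{equation}
Since $|\nabla\chi_{A_r}|\le\|V^r\|$, the functions $\chi_{A_r}$ are precompact in $L^1(Z)$, and each limit point $\chi$ satisfies $|\nabla\chi|=-\partial_d\chi$. Hence $\chi$ depends only on $y_d$. It equals $\chi_D$ where $\beta>0$, and therefore everywhere. Now \eqref{eq:excess2} shows that $\|V^r\|$ converges weakly-$*$ to $-\partial_d\chi_D$, which is $\Ha^n$ restricted to $\{y_d=0\}$.

We apply Lemma~\ref{lem:trace} with $g=rf(r\,\cdot)$ and $k=k_r$. Its constants do not depend on $r$, because only the bound $|k_r|\le1$ enters. Thus $\He_{V^r}$ is bounded in $L^q_{\rm loc}(\|V^r\|)$. By Lemma~\ref{lem:allard}, $V^r$ is in $Z'$ the multiplicity one graph of a function $h_r$, and $h_r\to0$ in $C^1(\overline{B_4'})$. Since $\chi_{A_r}$ is constant on either side of this graph and converges to $\chi_D$, the set $A_r\cap Z'$ is the subgraph. With
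\[
\mathcal M(h)=\di\frac{\nabla h}{\sqrt{1+|\nabla h|^2}},\qquad\hat g_r(y')=g_r(y',h_r(y')),
\]
relation \eqref{eq:thetaH} and the trace inequality give
\begin{gather}
-\frac\sigma2\mathcal M(h_r)=rf(0)+r\hat g_r+k_r(\cdot,h_r)\qquad\text{weakly in }B_4',\label{eq:graph}\\
\|\hat g_r\|_{L^q(B_4')}\le C\|g_r\|_{W^1_p(Z)}\to0 .\label{eq:small}
\end{gather}

\emph{Step 5: The graph passes above the origin.} Choose a smooth $b\ge0$, independent of $r$, which vanishes in $B_3'$ and is positive on $\partial B_4'$. Put $\underline h_r=r\psi-b$. If $\|b\|_{C^2}$ is small enough, then for all small $r$
\begin{equation}\label{eq:sub}
-\frac\sigma2\mathcal M(\underline h_r)\le rf(0)+\beta\qquad\text{in }B_4' .
\end{equation}
Indeed, in $B_3'$ the left-hand side is $-\frac\sigma2r\Delta\psi+O(r^3)$ and we use \eqref{eq:psi}. Outside $B_3'$ it is at most $\frac12$, while $\beta=1$.

The function $z_r=\underline h_r-h_r$ is negative on $\partial B_4'$ for small $r$. On the open set $\{z_r>0\}$ we have $h_r<r\psi$, and so $k_r(\cdot,h_r)=\beta$. Subtracting \eqref{eq:graph} from \eqref{eq:sub} we find
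\[
-\di(\mathcal A_r\nabla z_r)\le\frac{2r}\sigma|\hat g_r|\qquad\text{in }\{z_r>0\}.
\]
Here $\mathcal A_r$ is the average of the Hessian of $\sqrt{1+|\cdot|^2}$ over the segment from $\nabla h_r$ to $\nabla\underline h_r$. It is bounded and elliptic, uniformly in $r$. Since $q>n$, the weak maximum principle (\cite[Theorem 8.16]{GT}; for $n=1$ test with $(z_r)_+$) and \eqref{eq:small} yield
\[
\sup_{B_4'}z_r\le Cr\|\hat g_r\|_{L^q(B_4')}=o(r).
\]
In particular, $h_r(0)\ge\lambda r-o(r)>0$ for small $r$.

\emph{Step 6: Conclusion.} Fix such an $r$. The origin lies strictly below the graph of $h_r$. By Theorem~\ref{thm:T}, $w_j\to1$ uniformly in a neighbourhood of it. Since $\tilde u_j\ge w_j-\te_j\zeta$, the first part of Lemma~\ref{lem:sup} shows that $\tilde u_j\to1$ uniformly in this neighbourhood. By the third part, $0\notin\spt\|V\|$. This is a contradiction.
\end{proof}

\section{Second Order Contact}\label{sec:contact}

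Proposition~\ref{prop:contact} is a statement about varifolds alone and is closely related to results of Sch\"atzle \cite{S04}. For completeness we prove it by the argument for the mean value inequality of Michael and Simon \cite{MS}.

\begin{proof}[Proof of Proposition~\ref{prop:contact}]
Let $g=(1+|\He_V|)\chi_{U\setminus M}$. The Radon measure $g^q\|V\|$ gives no mass to $M$, so its $n$-dimensional density vanishes at $\Ha^n$-almost every point of $M$. Let $x_0=0$ be such a point of $\spt\|V\|$. Then
\begin{equation}\label{eq:dens}
\|g\|_{L^q(B_r;\|V\|)}=o(r^{n/q}),\qquad\|V\|(B_r\setminus M)=o(r^n).
\end{equation}
Near $0$, write $M$ as the graph of a $C^2$-function $h$ and put
\[
z(x)=x_d-h(x'),\qquad\Lambda(r)=\sup\{|z(x)|:x\in\spt\|V\|\cap B_r\}.
\]
We have to show that $\Lambda(r)=o(r^2)$.

For $\tau>0$ let $\phi=\Gamma(z)$ with $\Gamma(t)=\sqrt{t^2+\tau^2}-\tau$. We have $0\le\phi\le|z|$, $\Gamma''\ge0$, $|\Gamma'|\le1$, and $\Gamma'(z)=0$ on $M$. Therefore
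\[
\di_S\nabla\phi+\He_V\cdot\nabla\phi\ge\Gamma'(z)\big(\di_S\nabla z+\He_V\cdot\nabla z\big)\ge-Cg .
\]
For non-negative $\xi\in C_c^1$ supported near $0$, the first variation in the direction $\xi\nabla\phi$ gives
\begin{equation}\label{eq:subh}
\int\nabla^S\xi\cdot\nabla^S\phi\,d\|V\|\le C\int\xi g\,d\|V\| ,
\end{equation}
where $\nabla^S$ is the tangential gradient.

Let $r$ be small, $y\in B_r$, $0<s\le r$ and $\Theta(s)=s^{-n}\int\gamma_s\phi\,d\|V\|$. Taking the first variation in the direction $\phi\gamma_s\,(x-y)$ and using \eqref{eq:gamma}, we get
\[
s^{n+1}\Theta'(s)\ge\int\gamma_s\,(x-y)\cdot\nabla^S\phi\,d\|V\|-s\int_{B_s(y)}\phi|\He_V|\,d\|V\| .
\]
The function $\xi(x)=\int_{|x-y|}^\infty t\gamma(t/s)\,dt$ vanishes outside $B_s(y)$ and satisfies $0\le\xi\le s^2$ and $\nabla\xi=-\gamma_s\,(x-y)$. We use it in \eqref{eq:subh}. With H\"older's inequality and Lemma~\ref{lem:trace} it follows that
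\[
\Theta'(s)\ge-Cs^{1-n/q}\|g\|_{L^q(B_{2r};\|V\|)}-Cs^{-n/q}\Lambda(2r).
\]
For $\|V\|$-almost every $y$ we have $\liminf_{s\to0}\Theta(s)\ge c\phi(y)$, because $\theta\ge1$. On the other hand, $\Theta(r)\le r^{-n}\|V\|(B_{2r}\setminus M)\Lambda(2r)$. We integrate over $(0,r)$, let $\tau\to0$ and take the supremum over $y$. By \eqref{eq:dens} and $q>n$,
\[
\Lambda(r)\le o(1)\Lambda(2r)+o(r^2).
\]
Thus $N(r)=\Lambda(r)/r^2$ satisfies $N(r)\le\frac12N(2r)+o(1)$ for small $r$. By iteration $N$ is bounded, and then $\limsup_{r\to0}N(r)=0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ADG} H.~Abels, D.~Depner, H.~Garcke, Existence of weak solutions for a diffuse interface model for two-phase flows of incompressible fluids with different densities, J. Math. Fluid Mech. 15 (2013).
\bibitem{AGGi} H.~Abels, H.~Garcke, A.~Giorgini, Global regularity and asymptotic stabilization for the incompressible Navier--Stokes--Cahn--Hilliard model with unmatched densities, Math. Ann. 389 (2024).
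\bibitem{AGG} H.~Abels, H.~Garcke, G.~Gr\"un, Thermodynamically consistent, frame indifferent diffuse interface models for incompressible two-phase flows with different densities, Math. Models Methods Appl. Sci. 22 (2012).
\bibitem{AL} H.~Abels, D.~Lengeler, On sharp interface limits for diffuse interface models for two-phase flows, Interfaces Free Bound. 16 (2014).
\bibitem{AM} H.~Abels, A.~Marquardt, Sharp interface limit of a Stokes/Cahn--Hilliard system, Part I: Convergence result, Interfaces Free Bound. 23 (2021).
\bibitem{AP} H.~Abels, A.~Poiatti, Weak solutions to a sharp interface model for a two-phase flow of incompressible viscous fluids with different densities, preprint (2025).
\bibitem{AR} H.~Abels, M.~R\"oger, Existence of weak solutions for a non-classical sharp interface model for a two-phase flow of viscous, incompressible fluids, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
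\bibitem{AW} H.~Abels, J.~Weber, Local well-posedness of a quasi-incompressible two-phase flow, J. Evol. Equ. 21 (2021).
\bibitem{ABC} N.~Alikakos, P.~Bates, X.~Chen, Convergence of the Cahn--Hilliard equation to the Hele-Shaw model, Arch. Ration. Mech. Anal. 128 (1994).
\bibitem{Al} W.~K.~Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).
\bibitem{Ch} X.~Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation, J. Differential Geom. 44 (1996).
\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{Gi} A.~Giorgini, Well-posedness of the two-dimensional Abels--Garcke--Gr\"un model for two-phase flows with unmatched densities, Calc. Var. Partial Differential Equations 60 (2021).
\bibitem{GOW} M.~Grasselli, B.~Ouyang, H.~Wu, Well-posedness of strong solutions for a thermodynamically consistent diffuse-interface model for incompressible two-phase flows with a soluble surfactant, arXiv:2610.10009.
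\bibitem{HS} S.~Hensel, K.~Stinson, Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow, Arch. Ration. Mech. Anal. 248 (2024).
\bibitem{HT} J.~Hutchinson, Y.~Tonegawa, Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory, Calc. Var. Partial Differential Equations 10 (2000).
\bibitem{Le} N.~Q.~Le, A Gamma-convergence approach to the Cahn--Hilliard equation, Calc. Var. Partial Differential Equations 32 (2008).
\bibitem{LT} Y.~Liu, Y.~Tonegawa, The sharp interface limit of the two-dimensional Navier--Stokes/Allen--Cahn system as a Brakke flow, arXiv:2611.04631.
\bibitem{LM} S.~Luckhaus, L.~Modica, The Gibbs--Thompson relation within the gradient theory of phase transitions, Arch. Ration. Mech. Anal. 107 (1989).
\bibitem{Me} U.~Menne, Second order rectifiability of integral varifolds of locally bounded first variation, J. Geom. Anal. 23 (2013).
\bibitem{MS} J.~H.~Michael, L.~Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, Comm. Pure Appl. Math. 26 (1973).
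\bibitem{Mo} L.~Modica, The gradient theory of phase transitions and the minimal interface criterion, Arch. Ration. Mech. Anal. 98 (1987).
\bibitem{Ro} M.~R\"oger, Existence of weak solutions for the Mullins--Sekerka flow, SIAM J. Math. Anal. 37 (2005).
\bibitem{RT} M.~R\"oger, Y.~Tonegawa, Convergence of phase-field approximations to the Gibbs--Thomson law, Calc. Var. Partial Differential Equations 32 (2008).
\bibitem{S97} R.~Sch\"atzle, A counterexample for an approximation of the Gibbs--Thomson law, Adv. Math. Sci. Appl. 7 (1997).
\bibitem{S01} R.~Sch\"atzle, Hypersurfaces with mean curvature given by an ambient Sobolev function, J. Differential Geom. 58 (2001).
\bibitem{S04} R.~Sch\"atzle, Quadratic tilt-excess decay and strong maximum principle for varifolds, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004).
\bibitem{Si} L.~Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.
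\bibitem{St} M.~Struwe, \emph{Variational Methods}, 4th ed., Springer, 2008.
\bibitem{To} Y.~Tonegawa, A diffused interface whose chemical potential lies in a Sobolev space, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005).
\bibitem{Zi} W.~P.~Ziemer, \emph{Weakly Differentiable Functions}, Springer, 1989.
\end{thebibliography}

\end{document}
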